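\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\de}{{\rm d}}
\newcommand{\di}{\partial}
\newcommand{\LL}{{\cal L}}
\newcommand{\TT}{{\cal T}}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large\bf The Cauchy Horizon of a Spinning Black Hole\\[2mm]
in $(2+1)$ Dimensions without Symmetry}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve the nonlinear Einstein-scalar equations, from infinity to the Cauchy
horizon, for small perturbations of any non-extremal spinning BTZ black hole.
No symmetry or decay law is assumed. The metric and field reach the horizon
with H\"older exponent $\beta=\Delta r_-/(r_+-r_-)$, where the integer
$\Delta\ge2$ is the conformal dimension of the field. For non-integer $\beta$
this exponent is generically sharp; for integer $\beta$ we obtain every smaller
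one. Mass inflation is generic if $\beta\le1/2$ and never occurs if
$\beta>1/2$. Near extremality every such spacetime continues through the
horizon as a classical solution, so that strong cosmic censorship fails at
every finite order of differentiability.
\end{abstract}

Whether general relativity predicts the fate of an observer inside a rotating
black hole depends on what happens at the inner horizon. In the stationary
solutions this surface is a Cauchy horizon, which the observer crosses unharmed
into a region that the initial data do not determine. Penrose noticed that
infalling radiation is infinitely blueshifted there \cite{Penrose}. His strong
cosmic censorship conjecture asserts that generic data allow no regular
continuation.

The back reaction of this radiation was computed in null dust models by Poisson
and Israel \cite{PI} and by Ori \cite{Ori}. The mass function diverges although
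the metric stays continuous, as Dafermos later proved for spherical scalar
fields \cite{Daf}. For Kerr black holes there are now theorems without symmetry
on the exterior \cite{Hintz}, on the continuity of the metric \cite{DL} and on
the formation of the singularity \cite{Gur,LS}. When $\Lambda>0$, spherical
solutions with a prescribed, rapidly decaying tail can instead have a regular
Cauchy horizon \cite{CGNS}.

In $(2+1)$ dimensions mass inflation was found by Husain \cite{Husain}, and for
the spinning BTZ black hole \cite{BTZ} by Chan, Chan and Mann \cite{CCM}. The
latter authors used a circularly symmetric Ori model with an assumed power law
tail, and suggested that a continuation through the horizon might be
constructed. Linear perturbations of BTZ actually decay exponentially
\cite{BSS}. Dias, Reall and Santos \cite{DRS} showed by a mode analysis that a
test scalar field of dimension $\Delta$ is $C^k$ at the Cauchy horizon when
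\begin{equation}
 k<\beta:=\frac{\Delta\,r_-}{r_+-r_-}\,, \label{beta}
\end{equation}
which holds for any $k$ close enough to extremality (see also \cite{HWZ}).
Numerical collapse with a circularly symmetric metric agrees with this picture
\cite{PP}. An Ori model fed with the retrograde quasinormal mode gives mass
inflation for $\beta<1/2$ \cite{BKS}. However, (\ref{beta}) was derived from an
exact coincidence between interior and exterior quasinormal frequencies, which
removes the most slowly decaying modes. To our knowledge it has not been shown
that the conclusion survives back reaction.

We show here that it does, for the full initial value problem and with no
symmetry assumption. We also locate the threshold for mass inflation and
construct the continuation. Our main tool is a double null foliation whose
leaves wind around the black hole and whose generators are tangent to infinity.
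It turns the exterior and interior problems into a single symmetric hyperbolic
system, in which $\beta$ is a damping rate. We borrow the use of weighted double
null estimates from Luk \cite{Luk} and the method of propagating constraints
from Friedrich \cite{Fr}.

%%% background

We take $\Lambda=-1$ and $8\pi G=1$. The field equations are
\begin{equation}
 R_{\mu\nu}=(\mu\phi^2-2)\,g_{\mu\nu}+\di_\mu\phi\,\di_\nu\phi ,\qquad
 \Box\phi=\mu\phi ,\qquad \mu=\Delta(\Delta-2), \label{EKG}
\end{equation}
with $\Delta\ge2$ an integer and the reflecting condition $\phi=O(r^{-\Delta})$.
For $\Delta=2$, the duality $F\propto *\de\phi$ makes this the Einstein-Maxwell
system with zero net charge.

Fix $0<r_-<r_+$, so that $M=r_+^2+r_-^2$ and $|J|=2r_+r_-$, and put
\[
 a=r_++r_-,\qquad b=r_+-r_-,\qquad c=r_-,\qquad D=2\Delta .
\]
Thus $a-b=2c$ and $b\beta=\Delta c$. The black hole is a quotient \cite{BTZ} of
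the Poincar\'e metric $z^{-2}(\de z^2-2\de U\de V)$. One sets
\begin{equation}
 U=-e^{-as}/a,\qquad V=v\,e^{bs},\qquad z=y\,e^{-cs} \label{coords}
\end{equation}
and gives $s$ the period $2\pi$. The usual radius is $r^2=c^2-2bv/y^2$. The
region $v<0$ covers one exterior and the interior, with infinity at $y=0$, the
event horizon at $ay^2=-2v$ and the Cauchy horizon at $v=0$. We write
$\tau=-\ln|v|$, which at infinity is $2b$ times the BTZ time.

The function $t=v+cy^2/2$ has timelike gradient for $v\le0$, $y>0$. We fix any
$t_*>0$ and work in
\[
 {\cal D}=\{-1\le v<0,\ t\le t_*\}.
\]
Its initial surface $\Sigma=\{v=-1,\ t\le t_*\}$ runs from infinity into the
black hole. Its future boundary includes the piece
${\cal H}=\{v=0,\ 0<cy^2<2t_*\}$ of the Cauchy horizon.

%%% equations

For the perturbed spacetime we keep $U$ and $V$ null:
\begin{equation}
 g=\frac1{z^2}\left[-\frac{2\,\de U\de V}{f}
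 +\frac{(\de z-\omega z\,\de U)^2}{h^2}\right]. \label{metric}
\end{equation}
The triad $\ell=\di_U+\omega z\di_z$, $n=z^2f\di_V$, $m=zh\di_z$ has
$g(\ell,n)=-1$ and $g(m,m)=1$, the other products being zero. Let
$\theta^\ell,\theta^n,\theta^m$ be its dual basis, and write
$\nabla\ell=B\ell+Pm$, $\nabla n=-Bn+Qm$, $\nabla m=Q\ell+Pn$. Since
$n=-\nabla U$ and $\ell\propto\nabla V$, the connection forms can be written
\begin{equation}
 B=\gamma\theta^\ell-(1+\alpha)\theta^m,\qquad
 P=\rho\theta^m-(1+\eta)\theta^n,\qquad
 Q=\sigma\theta^m-(1+\alpha)\theta^\ell. \label{conn}
\end{equation}
For BTZ, $f=h=1$ and $\omega,\gamma,\rho,\sigma,\alpha,\eta$ vanish. The absence
of torsion means
\begin{equation}
 [\ell,m]=-\rho m,\qquad [\ell,n]=(\eta-\alpha)m-\gamma n,\qquad
 [n,m]=-(2+\alpha+\eta)n-\sigma m . \label{comm}
\end{equation}
In three dimensions (\ref{EKG}) determines the whole Riemann tensor. With
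$\Pi=\de\phi$ and $E=(\Pi_m^2+\mu\phi^2)/2$, Einstein's equations assign these
values to the curvature forms:
\begin{equation}
\begin{array}{c|ccc}
 & (\ell,m) & (\ell,n) & (n,m)\\ \hline
 \de P+P\wedge B & -\Pi_\ell^2 & -\Pi_\ell\Pi_m & E-1\\
 \de Q-Q\wedge B & E-1 & \Pi_n\Pi_m & -\Pi_n^2\\
 \de B+Q\wedge P & \Pi_\ell\Pi_m & 1+\Pi_\ell\Pi_n+\Pi_m^2-E & -\Pi_n\Pi_m
\end{array} \label{curv}
\end{equation}
Written out, (\ref{comm}) and (\ref{curv}) consist of eight transport equations,
\begin{equation}
\begin{aligned}
 nh&=-\sigma h, & n\omega&=(\alpha-\eta)h,\\
 n\sigma&=-\sigma^2-\Pi_n^2, & \ell\rho&=(\gamma-\rho)\rho-\Pi_\ell^2,\\
 n\alpha&=\sigma(\eta-\alpha)+\Pi_n\Pi_m, &
 \ell\eta&=\rho(\alpha-\eta)+\Pi_\ell\Pi_m,\\
 n\gamma&=2\eta+2\alpha\eta-\alpha^2-\Pi_\ell\Pi_n-\Pi_m^2+E,\quad &
 \ell f&=-(\gamma+2\omega)f,
\end{aligned} \label{transp}
\end{equation}
and five constraints,
\begin{align}
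 mf&=(\alpha+\eta+2-2h)f, \label{C1}\\
 m\omega&=h\rho+\ell h, \label{C2}\\
 (m-2)\alpha&=\alpha^2+E-\ell\sigma-(\rho+\gamma)\sigma, \label{C3}\\
 (m-2)\eta&=\eta^2+E-n\rho-\rho\sigma, \label{C4}\\
 m\gamma&=-\ell\alpha-2\rho(1+\alpha)-\Pi_\ell\Pi_m. \label{C5}
\end{align}
In terms of $\Phi=\Pi_m-\Delta\phi$, the wave equation and $\de\Pi=0$ become
\begin{equation}
\begin{aligned}
 2\ell\Pi_n&=(m+\Delta-2)\Phi-2\alpha\Pi_m-\sigma\Pi_\ell-(\rho+2\gamma)\Pi_n,\\
 2n\Pi_\ell&=(m+\Delta-2)\Phi-2\eta\Pi_m-\sigma\Pi_\ell-\rho\Pi_n,\\
 \ell\Phi&=(m-\Delta)\Pi_\ell-\rho\Pi_m,\\
 n\Phi&=(m-\Delta-2-\alpha-\eta)\Pi_n-\sigma\Pi_m .
\end{aligned} \label{scalar}
\end{equation}

On the quotient, $\ell,\omega,\gamma,\rho,\Pi_\ell$ are $e^{as}$ times periodic
quantities, and $n,\sigma,\Pi_n$ are $e^{-as}$ times periodic quantities. We
strip off these factors, keeping the same letters, and extract the fall-off at
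infinity:
\begin{equation}
\begin{gathered}
 (h-1,\rho,\alpha,\eta)=y^D(\hat h,\hat\rho,\hat\alpha,\hat\eta),\qquad
 (f-1,\omega,\gamma)=y^{D-2}(\hat f,\hat\omega,\hat\gamma),\qquad
 \sigma=y^{D+2}\hat\sigma,\\
 \phi=y^\Delta\psi,\qquad \Pi_\ell=y^\Delta p,\qquad
 \Pi_n=y^{\Delta+2}q,\qquad \Phi=y^{\Delta+1}j .
\end{gathered} \label{hats}
\end{equation}
As is familiar for linear waves in anti-de Sitter space \cite{Bach}, we now
regard $y$ as $|x|$ with $x\in{\mathbb R}^D$. We regard $j$ as a radial vector
and write $\di$ for the gradient in $x$. Define
\begin{gather*}
 \LL=\di_s-bv\di_v+(c+\omega)\,x\cdot\di,\qquad \LL_k=\LL+k(c+\omega),\\
 S=\Delta\psi+x\cdot j,\qquad
 Y=(\Delta-2)y^{D-2}\hat h\,x\cdot j+y^D\hat\sigma p+\rho q .
\end{gather*}
Then $n\phi=\Pi_n$ and (\ref{transp}) read
\begin{equation}
\begin{gathered}
 f\di_v\psi=q,\qquad f\di_v\hat h=-h\hat\sigma,\qquad
 f\di_v\hat\omega=h(\hat\alpha-\hat\eta),\\
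 f\di_v\hat\sigma=-q^2-y^D\hat\sigma^2,\qquad
 f\di_v\hat\alpha=qS+y^D\hat\sigma(\hat\eta-\hat\alpha),\\
 f\di_v\hat\gamma=2\hat\eta+y^D(2\hat\alpha\hat\eta-\hat\alpha^2)-y^2pq
 -\tfrac12(S^2-\mu\psi^2),
\end{gathered} \label{Rn}
\end{equation}
\begin{equation}
 \LL_{D-2}\hat f=-f(\hat\gamma+2\hat\omega),\quad
 (\LL_D+a)\hat\rho=(\gamma-\rho)\hat\rho-p^2,\quad
 \LL_D\hat\eta=pS+\rho(\hat\alpha-\hat\eta), \label{Rl}
\end{equation}
while (\ref{scalar}) reads
\begin{align}
 2(\LL_{\Delta+2}-a)q-h\,\di\cdot j&=-Y-2y^{D-2}\hat\alpha S-2\gamma q,
 \label{Rq}\\
 2f\di_vp-h\,\di\cdot j&=-Y-2y^{D-2}\hat\eta S, \label{Rp}\\
 \LL_{\Delta+1}j-h\,\di p&=y^{D-2}x\,(\Delta\hat hp-\hat\rho S), \label{Rj1}\\
 f\di_vj-h\,\di q&=y^{D-2}x\,
 \big[\big((\Delta+2)\hat h-\hat\alpha-\hat\eta\big)q-\hat\sigma S\big].
 \label{Rj2}
\end{align}
Because $D$ is even, all coefficients are polynomials in $x$. Infinity has
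become the regular axis $x=0$. The {\em reduced system} consists of
(\ref{Rn})--(\ref{Rp}) and one positive combination of (\ref{Rj1}) and
(\ref{Rj2}).

%%% data and statement

Cauchy data on a spacelike surface determine the pull-backs of the coframe and
the connection in any frame. The Gauss-Codazzi constraints say that the
pull-backs of the torsion and curvature equations hold. Given the coordinates
(\ref{coords}) on the surface, choose the null frame near the background one in
which $\theta^\ell$ pulls back to $\de U$ and $\theta^n$ to a multiple of
$\de V$. This defines $f,h,\omega$. Since $\ell$ and $n$ are transverse to the
surface, the pulled-back connection has a unique expansion with
$B_n=P_\ell=Q_n=0$, and $\de\theta^\ell=0$ gives $B_m=Q_\ell$. Thus the data
determine all the variables (\ref{hats}).

We call data on $\Sigma$ {\em admissible} if they obey the constraints and these
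variables are smooth in $(s,x)$. Their {\em size} is the $C^N$ norm of the
variables. Admissibility is a boundary and corner condition and imposes no
symmetry. It holds for data induced by any solution for which $y^{-\Delta}\phi$
and $y^2g$ are smooth and invariant under $y\to-y$, with
$y^2(g-g_{\rm BTZ})=O(y^D)$. Indeed, in the frame $(\ell,n/y^2,m/y)$ the
connection then differs from that of BTZ by $O(y^{D-1})$, and parity supplies
the remaining power of $y$ in $\rho$ and $\sigma$.

Finally, let a circle of constant $v$ and $y$ have length $2\pi\bar r$ and
curvature vector $H$. We define its mass by
\begin{equation}
 {\cal M}=\bar r^{\,2}\big(1-\langle g(H,H)\rangle\big), \label{mass}
\end{equation}
where the brackets denote the average over arc length. In circular symmetry this
is the Hawking mass $r^2-(\nabla r)^2$, which equals $M-J^2/4r^2$ for BTZ.

Let $K$ be the least integer with $K\ge\beta$. Our result is the following.
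{\em There are $N$ and $\epsilon>0$, depending on $\Delta$, $r_\pm$ and $t_*$,
such that these statements hold for admissible data of size less than
$\epsilon$.
\begin{itemize}
\item[\rm(A)] The solution exists and is smooth throughout $\cal D$, with
$|\phi|\le C\epsilon y^\Delta$ and $|f-1|+|h-1|+|\omega|\le C\epsilon y^2$. In
the coordinates $(s,v,y)$, the Lorentzian metric and the field extend to
$\cal H$ in the H\"older class $C^\beta=C^{K-1,\beta-K+1}$. If $\beta$ is an
integer, they extend in $C^{\beta'}$ for all $\beta'<\beta$.
\item[\rm(B)] If $\beta$ is not an integer, then for a set of data which is open
and dense in the $C^\infty$ topology, $n^K\phi$ is unbounded along every
$n$-geodesic approaching $\cal H$, and the exponent in {\rm(A)} cannot be
increased.
\item[\rm(C)] Fix $y$ and approach $\cal H$. If $\beta>1/2$ then $\cal M$ is
bounded. If $\beta\le1/2$, then for an open dense set of data $\cal M$
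eventually lies between two positive multiples of $|v|^{2\beta-1}$, or of
$\ln(1/|v|)$ when $\beta=1/2$.
\item[\rm(D)] If $k\ge2$ is an integer and $\beta>k+6$, every one of these
spacetimes continues across $\cal H$ as a $C^k$ solution of {\rm(\ref{EKG})}.
Such a continuation exists just to the future of any circle $y={\rm const}$ of
$\cal H$, and it contains freely chosen scalar data.
\end{itemize}}

We use the standard theory of quasilinear symmetric hyperbolic systems
\cite{Kato}. In $d$ space dimensions, $H^N$ data with $N>d/2+1$ give a unique
local $H^N$ solution. It depends continuously on the data and propagates at
finite speed. It persists, with all its regularity, while its $C^1$ norm is
bounded and the system remains uniformly hyperbolic.

%%% constraints

We begin by finding all small admissible data. In this paragraph we restore the
factors $e^{\pm as}$. The vectors $m$ and $T=\ell-\kappa n$, with
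$\kappa=be^{2as}/(y^2f)$, are tangent to $\Sigma$. Hence $\Pi_m=m\phi$ and
$\Pi_\ell=T\phi+\kappa\Pi_n$ there. Define $\chi$ by $m\chi=-\alpha$ with
$\chi=0$ at $y=0$, and put $\rho_*=e^{-\chi}\rho$, $\sigma_*=e^\chi\sigma$ and
$\gamma_*=\gamma-T\chi$. We eliminate transverse derivatives with
(\ref{transp}). Equation (\ref{C1}) is unchanged, and together with (\ref{C2})
it gives $[T,m]=(\kappa\sigma-\rho)m$. Equations (\ref{C2})--(\ref{C5}) become
\begin{align*}
 m\omega&=h(\rho-\kappa\sigma)+Th,\\
 (m-2)\alpha&=\alpha^2+E-\rho\sigma+\kappa(\sigma^2+\Pi_n^2)
 -e^{-\chi}(T+\gamma_*)\sigma_*,\\
 (m-2)\eta&=\eta^2+E-\rho\sigma
 +\kappa^{-1}\big[\rho^2+\Pi_\ell^2+e^\chi(T-\gamma_*)\rho_*\big],\\
 m\gamma_*&=-(2+\alpha)\rho-\kappa\sigma\eta-(\Pi_\ell+\kappa\Pi_n)\Pi_m .
\end{align*}
Take $(\psi,q,\hat h,\hat\rho_*,\hat\sigma_*)$ as {\em free data}. These are five
arbitrary small smooth functions, periodic in $s$ and even in $y$. The operator
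$T$ now acts only on free data.

The periodic unknowns $X=y^{-D}(\alpha,\eta,\chi,f-1,\omega,\gamma_*)$ therefore
obey ordinary differential equations $(y\di_y+{\sf D})X=F$. The matrix $\sf D$
is constant and triangular, with eigenvalues $D-2$ and $D$, both positive. The
source $F$ is a smooth function of $y^2$, of $X$, and of the free data and their
$\di_s$ and $y\di_y$ derivatives. Both $F$ and $\di F/\di X$ vanish at BTZ.
Bounded solutions satisfy
\[
 X(s,x)=\int_0^1\lambda^{{\sf D}-1}F(s,\lambda x)\,\de\lambda ,
\]
and the right side is a contraction on a small ball in any fixed $C^k$. On
differentiating further, the highest derivative of $X$ always has the same small
coefficient $\di F/\di X$, so the solution is smooth. Thus small free data
parametrize small admissible data, and the dependence is smooth with a loss of
two derivatives.

%%% propagation

We check next that the constraints propagate. A $C^2$ solution of the reduced
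system defines, for $y>0$, a metric (\ref{metric}), a field $\phi$, a one-form
$\Pi$, and a metric connection (\ref{conn}) with some torsion $\TT$. Let $Z^P$
be the difference between $\de P+P\wedge B-P(\TT)$ and the two-form listed in
(\ref{curv}), and define $Z^Q$ and $Z^B$ likewise. Subtracting $P(\TT)$ amounts
to evaluating $\de P$ with the right sides of (\ref{comm}). Put also
\[
 I=\de\phi-\Pi,\qquad Z^\Pi=\de\Pi-\Pi(\TT)-\Delta\,I\wedge\theta^m .
\]
The form of the triad gives $\TT^\ell=0$ and $\TT^n(\ell,m)=0$. The reduced
equations then say that
\begin{equation}
 i_\ell\TT^n=i_\ell Z^P=0,\qquad i_n\TT^m=i_nZ^Q=i_nZ^B=0,\qquad i_nI=0,\qquad
 i_{\ell+\lambda n}Z^\Pi=0 \label{zero}
\end{equation}
for some function $\lambda>0$, and that $\nabla\cdot\Pi-\mu\phi=\Delta I(m)$.

The exterior derivative of each of these seven forms is a linear combination of
their undifferentiated components. For $\TT$ this is the first Bianchi identity,
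since the tensor in (\ref{curv}) has the Riemann symmetries. For $I$ and $Z^\Pi$
it then follows from the definitions. For $Z^P,Z^Q,Z^B$ it follows from the
second Bianchi identity. Up to torsion terms, the covariant exterior derivative
of the tensor in (\ref{curv}) is dual to the divergence of the stress tensor,
which is
\[
 \Pi_\nu(\nabla\cdot\Pi-\mu\phi)
 +\Pi^\lambda(\nabla_\lambda\Pi_\nu-\nabla_\nu\Pi_\lambda)-\mu\phi I_\nu .
\]
By (\ref{zero}) and Cartan's formula, the seven forms obey a homogeneous linear
system of transport equations along causal vectors. Their pull-backs to the
initial surface vanish by the constraints, so by (\ref{zero}) the forms
themselves vanish there. Over a finite interval of $\tau$, past-directed
characteristics from a point with $y>0$ stay away from $y=0$. Gronwall's
inequality now shows that the forms vanish everywhere. Hence (\ref{EKG}) and all
of (\ref{C1})--(\ref{scalar}) hold.

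Conversely, a solution with the same data and with the smoothness, parity and
fall-off described above can locally be put in the gauge (\ref{metric}) by
solving the eikonal equations. Equations (\ref{transp}) propagate the fall-off
(\ref{hats}), so it agrees with the solution of the reduced system.

%%% global existence

We turn to global existence. Assign grade $2$ to $q$ and $\hat\sigma$, grade $1$
to $j,\hat\alpha,\hat\eta$, and grade $0$ to the other variables. Let
$\zeta=|v|^{1/2}=e^{-\tau/2}$, and let $u$ be the vector of all the variables,
each multiplied by $\zeta$ to the power of its grade. For a variable $X$ of
grade $k$,
\[
 \zeta^k\LL X=(\LL+kb/2)(\zeta^kX),\qquad
 \zeta^{k+2}\di_vX=(\di_\tau+k/2)(\zeta^kX),
\]
where $\LL=b\di_\tau+\di_s+(c+\omega)x\cdot\di$. Inspection of
(\ref{Rn})--(\ref{Rj2}) shows that each monomial on the right has total grade at
most $k$ in an equation for $\LL X$, and at most $k+2$ in an equation for
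$\di_vX$. Rescaling therefore produces no negative power of $\zeta$.

Add the rescaled forms of (\ref{Rj1}) and (\ref{Rj2}). The reduced system
becomes
\begin{equation}
 {\sf A}^\mu(\zeta,x,u)\,\di_\mu u+{\sf B}u={\sf G}(\zeta,x,u), \label{SH}
\end{equation}
with polynomial coefficients. Here $\sf B$ is constant and $\sf G$ is at least
quadratic in $u$. The matrices ${\sf A}^\mu$ are symmetric, and diagonal except
on $p$, $\bar q=\zeta^2q$ and $\bar\jmath=\zeta j$. On that block the quadratic
form of ${\sf A}^\mu\xi_\mu$ is
\[
 \big[2\xi_\LL\bar q^2-2\zeta h\bar q\,\xi_x\cdot\bar\jmath
 +f\xi_\tau|\bar\jmath|^2\big]
 +\big[2f\xi_\tau p^2-2\zeta hp\,\xi_x\cdot\bar\jmath
 +\xi_\LL|\bar\jmath|^2\big],
\]
where $\xi_\LL=\xi(\LL)$. The whole form is positive when $\xi_\LL,\xi_\tau>0$
and $2f\xi_\LL\xi_\tau>\zeta^2h^2|\xi_x|^2$. For small $u$ this holds for
$\xi=\de\tau$. It also holds for $\xi=\de t$, for which $\xi_\tau=\zeta^2$,
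$\xi_x=cx$ and $\xi_\LL=b|v|+c(c+\omega)y^2$. So (\ref{SH}) is symmetric
hyperbolic and $t=t_*$ is an outflow boundary. By uniqueness its solution stays
radial in $x$.

Let $\|\cdot\|$ be the $C^{N-\Delta-2}$ norm in $(s,x)$ on a slice of constant
$\tau$. Suppose that $\|u\|\le C_1\epsilon$ on some interval starting at
$\tau=0$, with $C_1^2\epsilon\le1$. We shall improve this bound, with constants
$C$ that do not depend on $C_1$.

Consider the $H^N$ energy of (\ref{SH}), with measure $\de s\,\de^Dx$. Since
$(\Delta+2)c-a+b=\Delta c$ and $D-2\ge\Delta$, the constant accompanying $\LL$
is at least $\Delta c$ in every rescaled equation. This is exactly half the
divergence of $c\,x\cdot\di$. The constants accompanying $\di_\tau$ are
non-negative, and commuting with $\di$ adds $c$ to those accompanying $\LL$.
Thus the background principal part and the diagonal of $\sf B$ together cause no
growth. The off-diagonal entries of $\sf B$ feed only
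\[
 q\to\psi,\qquad \hat\sigma\to\hat h,\qquad
 (\hat\alpha,\hat\eta)\to(\hat\omega,\hat\gamma)\to\hat f .
\]
If we weight $\psi,\hat h,\hat\omega,\hat\gamma$ by a small constant $\nu$ and
$\hat f$ by $\nu^2$, these entries become $O(\nu)$. The remaining terms are
bounded by the usual product and commutator inequalities. Their constants are
uniform, because each slice is a circle times a ball whose radius stays in a
compact subset of $(0,\infty)$. The weighted energy $\cal E$ therefore satisfies
\begin{equation}
 \de{\cal E}/\de\tau\le\big(C\nu+C_\nu\|u\|_{C^1}\big)\,{\cal E}. \label{energy}
\end{equation}
Choosing first $\nu$ and then $\epsilon$ small gives
$\|u\|_{H^N}\le C\epsilon e^{\tau/4}$.

By Sobolev's inequality in $D+1$ dimensions,
$\|\di u\|\le C\epsilon e^{\tau/4}$. The off-diagonal derivative terms in
(\ref{SH}) all carry a factor $\zeta$, so their norm is at most
$C\epsilon e^{-\tau/4}$. Treating them as sources leaves only transport
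equations.

Let $u_+$ denote the components of positive grade. Their equations have no
off-diagonal entries of $\sf B$, and their damping rates per unit $\tau$ are at
least $\min(\beta,1/2)$. By the grading, each nonlinear term in them contains a
factor $u_+$ or $\zeta$. With $2\delta=\min(\beta,1/4)$, differentiating in
$(s,x)$ and integrating along characteristics gives
\[
 \|u_+(\tau)\|\le C\epsilon e^{-2\delta\tau}
 +C\epsilon\int_0^\tau e^{-2\delta(\tau-\tau')}
 \big(C_1\|u_+(\tau')\|+e^{-\tau'/4}\big)\,\de\tau' ,
\]
so that $\|u_+\|\le C\epsilon e^{-\delta\tau}$. Every term in the
$\tau$-derivatives of $\psi,p,\hat h,\hat\omega,\hat\gamma$ also contains $u_+$
or $\zeta$. These derivatives are therefore at most $C\epsilon e^{-\delta\tau}$,
and the five variables are bounded by $C\epsilon$. The damped equations
(\ref{Rl}) give the same bound for $\hat f$ and $\hat\rho$.

Hence $\|u\|\le C\epsilon$. Taking $C_1=2C$ improves the supposed bound, so the
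solution exists on all of $\cal D$ and obeys the inequalities in (A). Since
$y^2=2be^{-\tau}/(r^2-r_-^2)$, they show in particular that the exterior
converges exponentially to BTZ.

%%% regularity

Consider next the regularity in $v$. From here on, an estimate $O(\cdot)$
includes derivatives in $(s,x)$ up to a large order. This order drops by a fixed
amount in each of finitely many steps, which determines $N$. Let $W_\lambda$ be
$1$, $1+\tau$ or $|v|^\lambda$ according as $\lambda$ is positive, zero or
negative. We need two elementary facts.

The first is that a smooth radial function vanishing on the axis satisfies
\begin{equation}
 y^{-2}X(x)=\frac1{D-2}\int_0^1(\lambda-\lambda^{D-1})\,
 (\di\cdot\di X)(\lambda x)\,\de\lambda . \label{div}
\end{equation}
Division by $y^2$ thus costs only two derivatives.

The second concerns the equation
\begin{equation}
 (\LL+b\lambda'+\Gamma)X=F,\qquad \Gamma=y^2O(\epsilon),\qquad
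 X|_\Sigma=O(\epsilon). \label{T}
\end{equation}
It implies $X=O(\epsilon W_\lambda)$ in either of the cases
\[
 \lambda'>\lambda,\quad F=O(\epsilon W_\lambda);\qquad\qquad
 \lambda'=\lambda,\quad F=O(\epsilon)+y^2O(\epsilon W_\lambda).
\]
To see this, note that $y$ grows exponentially along $\LL$ and is bounded in
$\cal D$. Hence $\int y^2\de\tau\le C$ along every characteristic, and the
undifferentiated bound follows by integration. An $s$-derivative preserves the
form of the source. An $x$-derivative may remove the factor $y^2$, but it raises
$\lambda'$ by $c/b$ and so leads to the first case. The commutators with
$\Gamma$ and $\omega\,x\cdot\di$ are sources of the same kinds with an extra
factor $\epsilon$, and can be absorbed.

Call all variables other than $q$ and $\hat\sigma$ {\em regular}. We claim that
for $0\le k\le K$,
\begin{equation}
 \di_v^k(\mbox{regular})=O(\epsilon W_{\beta-k}),\qquad
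 \di_v^{k-1}q=O(\epsilon W_{\beta-k}),\qquad
 \di_v^{k-1}\hat\sigma=O(\epsilon W_{2\beta-k}), \label{claim}
\end{equation}
the last two being omitted for $k=0$. On $\Sigma$ all these derivatives are
$O(\epsilon)$, by the equations.

For $k=0$ the variables of grade zero have been dealt with. From $\Pi_m=m\phi$
and (\ref{C1}),
\[
 j=h\,\di\psi+\Delta y^{D-2}\hat h\psi\,x,\qquad
 \hat\alpha+\hat\eta=2\hat h+\frac hf\,y^{-2}(x\cdot\di+D-2)\hat f ,
\]
so both are $O(\epsilon)$ by (\ref{div}). The equation
$(\LL_D+2\rho)\hat\eta=pS+\rho(\hat\alpha+\hat\eta)$ has the form (\ref{T}). It
bounds $\hat\eta$, and hence $\hat\alpha$.

Now let $1\le k\le K$ and assume (\ref{claim}) at lower orders. As $k-1<\beta$,
all the lower-order quantities are $O(\epsilon)$. We use
$[\di_v,\LL]=-b\di_v+(\di_v\omega)\,x\cdot\di$ and proceed in four steps.

(i) The constraint (\ref{C3}) can be written
\[
 (\LL_{D+2}-a+\rho+\gamma)\hat\sigma
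 =y^{-2}\big[2\hat\alpha-h(x\cdot\di+D)\hat\alpha+y^D\hat\alpha^2
 +\tfrac12(S^2+\mu\psi^2)\big].
\]
The bracket contains only regular variables, and it vanishes on the axis because
the left side is smooth. Also $(D+2)c-a=b(2\beta-1)$. Applying $\di_v^{k-1}$ and
(\ref{div}) gives (\ref{T}) with $\lambda'=2\beta-k$ and $F=O(\epsilon)$. This
proves the claim for $\hat\sigma$.

(ii) Applying $\di_v^{k-1}$ to (\ref{Rq}) gives
\begin{equation}
 \big(\LL+b(\beta-k)+\Gamma\big)\,\di_v^{k-1}q
 =-\tfrac12y^Dp\,\di_v^{k-1}\hat\sigma+O(\epsilon), \label{key}
\end{equation}
with $\Gamma=(\Delta+2)\omega+\gamma+\rho/2$. This proves the claim for $q$. On
the axis the right side of (\ref{key}) is exactly
$\frac12\di_v^{k-1}\di\cdot j$.

(iii) Equations (\ref{Rn}), (\ref{Rp}) and (\ref{Rj2}) give the $v$-derivatives
of $\psi,\hat h,\hat\omega,\hat\alpha,\hat\gamma,p,j$ as expressions of degree
at most one in $q$, $\di q$ and $\hat\sigma$. Applying $\di_v^{k-1}$ proves the
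claim for these variables. More precisely, $\di_v^k\hat\omega=O(\epsilon)$ and
$\di_v^k\hat\gamma=O(\epsilon)+y^2O(\epsilon W_{\beta-k})$.

(iv) Apply $\di_v^k$ to the equations (\ref{Rl}) in the order written. Each
takes the form (\ref{T}) with $\lambda'\ge\beta-k$ and
$F=O(\epsilon W_{\beta-k})$. Equality occurs only for $\hat f$ with $\Delta=2$,
and there the sharper bounds in (iii) put us in the second case.

This completes the induction. The $K$-th derivatives of $\psi,f,h,\omega$ are
$O(W_{\beta-K})$, which on integration gives the stated H\"older continuity. In
the periodic variables the metric is
\begin{equation}
 g=\frac1{y^2}\left[-\frac{2\,\de s\,(\de v+bv\,\de s)}{f}
 +\frac{\big(\de y-(c+\omega)y\,\de s\big)^2}{h^2}\right],
\end{equation}
which is non-degenerate on $\cal H$. Statement (A) follows.

The surface $\cal H$ is null, and it is still a Cauchy horizon. Indeed, take
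points approaching it along $n$ and follow $\LL$ backwards from them to any
fixed $\tau$. The resulting points tend to $y=0$. The past of a point of
$\cal H$ therefore accumulates on infinity at arbitrarily late times.

%%% sharpness

To prove (B), let $\beta$ be a non-integer and put
${\cal A}=|v|^{K-\beta}\di_v^{K-1}q$. By (\ref{claim}) and (\ref{key}),
${\cal A}=O(\epsilon)$ and $(\LL+\Gamma){\cal A}$ decays exponentially in
$\tau$. On the axis $\LL+\Gamma=b\di_\tau+\di_s$, so $\cal A$ has the limit
\begin{equation}
 A_{\rm in}(s)={\cal A}\big|_{\tau=0,\,x=0}(s)+\frac1{2b}\int_0^\infty
 e^{(\beta-K)\tau}\,(\di_v^{K-1}\di\cdot j)\big|_{x=0}(\tau,s+\tau/b)\,\de\tau
 \label{Ain}
\end{equation}
along each characteristic. This is a continuous periodic function.

Off the axis, follow $\LL$ backwards from time $\tau$ to time $\tau/2$. The
quantity $s-\tau/b$ is constant on the way, and the endpoint is exponentially
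close to the axis. Hence, for some $\delta'>0$,
\begin{equation}
 \di_v^{K-1}q=|v|^{\beta-K}\Big[{\cal G}\,A_{\rm in}(s-\tau/b)+{\cal R}\Big],
 \qquad \tfrac12\le{\cal G}\le2,\qquad |{\cal R}|\le C|v|^{\delta'},
 \label{asym}
\end{equation}
where ${\cal G}=\exp(-b^{-1}\!\int\Gamma\,\de\tau)$.

The curves of constant $s$ and $y$ are the $n$-geodesics, and their affine
distance from $\cal H$ is comparable to $|v|$. Along them $n^K\phi$ equals
$y^{\Delta+2K}f^{K-1}\di_v^{K-1}q$ plus bounded terms, and the argument
$s-\tau/b$ sweeps repeatedly around the circle. If $A_{\rm in}\not\equiv0$, then
$|n^K\phi|$ is comparable to $|v|^{\beta-K}$ on a sequence of intervals of length
comparable to $|v|$. So $\phi$ has no H\"older exponent greater than $\beta$ as
a function of the affine parameter.

It remains to show that this case is generic. We treat at the same time the
outgoing amplitude $A_{\rm out}(s)=\psi|_{v=0,\,x=0}$. Both amplitudes are limits
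of quantities at finite $\tau$, uniformly in the data, so they depend
continuously on the data. The condition that neither vanishes identically is
therefore open.

For density, observe that all our equations, linearized about BTZ, are solved by
\[
 \psi^{\rm lin}=1+|v|^\beta,\qquad q^{\rm lin}=-\beta|v|^{\beta-1},\qquad
 p^{\rm lin}=\Delta c,
\]
with the other variables zero. Its amplitudes are non-zero constants. Given a
solution $u$, add $\xi(2,-\beta,0,0,0)$ to its free data, with $\xi$ small, and
call the new solution $u'$. The remainder $w=u'-u-\xi u^{\rm lin}$ is
$O(\epsilon\xi)$ on $\Sigma$. Subtracting the equations (\ref{SH}) gives
\[
 {\sf A}^\mu(u')\di_\mu w+{\sf B}w=O(\epsilon)\,w+O(\epsilon\xi).
\]
The estimate leading to (\ref{energy}) applies to this linear system. For a
fixed positive $\delta''<K-\beta$ and small enough $\epsilon$, it shows that
every variable $X$ of grade zero satisfies
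\begin{equation}
 X'-X=\xi X^{\rm lin}+O(\epsilon\xi e^{\delta''\tau}). \label{diff}
\end{equation}

The proof of (\ref{claim}) for $k\le K-1$ obtains each new quantity from earlier
ones, all $O(\epsilon)$, by four operations. These are taking smooth functions,
differentiating in $(s,x)$, applying (\ref{div}), and solving (\ref{T}) with
$\lambda'>0$. The corresponding linearized quantities are bounded. The first
three operations clearly preserve (\ref{diff}). For the fourth, the primed
transport operator applied to $X'-X-\xi X^{\rm lin}$ gives
\[
 (F'-F-\xi F^{\rm lin})
 -\big[(\omega'-\omega)\,x\cdot\di+\Gamma'-\Gamma\big]X
 -\xi\,(\omega'x\cdot\di+\Gamma')X^{\rm lin}.
\]
This is $O(\epsilon\xi e^{\delta''\tau})$, and the positive damping preserves
that bound.

Thus (\ref{diff}) holds for $j$ and for $\di_v^{K-1}j$. Inserting it in
(\ref{Ain}) gives
\[
 A'_{\rm in}-A_{\rm in}=\xi A_{\rm in}^{\rm lin}+O(\epsilon\xi).
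\]
The same formula for $A_{\rm out}$ follows by integrating the axis equations
$\big(\LL+b(\beta-1)\big)q=\frac12\di\cdot j$ and $\di_v\psi=q$. An amplitude
that vanishes identically is therefore made non-zero by every small $\xi\ne0$.
This proves density, and with it (B).

%%% mass

We can now compute the mass. At fixed $y>0$ the circles have tangent
\[
 \di_s=\ell-\frac{c+\omega}{h}\,m+\frac{bv}{y^2f}\,n .
\]
The unit tangent $e$ therefore has $e^n=O(v)$ and $(e^m)^2=1+O(v)$. Stripping
off the factors $e^{\pm as}$ changes $B$ only by $-a\,\de s$. By (\ref{claim}),
$v\sigma$ and all connection coefficients other than $\sigma$ are bounded. From
(\ref{conn}), the vector $H=\nabla_ee$ has components
\[
 H^\ell=\sigma+O(1),\qquad H^n=\rho+O(v),\qquad H^m=O(1),
\]
so that
\begin{equation}
 {\cal M}=2\bar r^{\,2}\langle\rho\sigma\rangle+O(1). \label{Mrs}
\end{equation}
By (\ref{claim}) this is $O(W_{2\beta-1})$, which gives the upper bounds in (C).

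Let $\beta\le1/2$ and suppose that neither amplitude vanishes identically. Then
$K=1$, and (\ref{Rn}) gives $\di_v\hat\sigma\le-q^2/f$. Integrating with
(\ref{asym}), we find that $-\sigma$ eventually exceeds a positive multiple of
$W_{2\beta-1}$, uniformly around the circle.

The equation (\ref{Rl}) for $\hat\rho$ extends to $v=0$, because
$v\di_v\hat\rho\to0$. Each generator of $\cal H$ spirals into the axis towards
the past, and $\hat\rho$ is bounded along it. So $-\hat\rho$ is an integral of
$p^2$ over the past of the generator, with a positive weight. On the limiting
circle $p=(\di_s+\Delta c)A_{\rm out}$, which does not vanish identically
because $A_{\rm out}$ is periodic and non-zero. Hence $\rho<0$ everywhere on
$\cal H$. Equation (\ref{Mrs}) now gives the lower bound in (C).

%%% continuation

Lastly we construct the continuation (D). The spacelike surface $t=t_0$, with
$0<t_0<t_*$, meets $\cal H$ in a circle. Use $(s,v)$ as coordinates on it. If
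$\beta>k+6$, then by (\ref{claim}) the pulled-back coframe and connection, the
field and its normal derivative are $C^{k+5}$ up to $v=0$. Extend the field, its
normal derivative, and the $v$-components of the coframe and connection to $v>0$
as arbitrary $C^{k+5}$ functions.

The pulled-back torsion and curvature equations are then six ordinary
differential equations in $v$ for the six $s$-components. Their sources are
algebraic in the coframe and in known functions. They have a $C^{k+4}$ solution
for small $v>0$, so we have extended the Cauchy data subject to the constraints.
Rotating the frame as described earlier gives $C^{k+3}$ data for the reduced
system, unchanged for $v\le0$.

Now use the sum of (\ref{Rj1}) and (\ref{Rj2}) with no rescaling. Near the circle
this system is symmetric hyperbolic with $t$ as time. After cutting off the data
away from the circle, it has an $H^{k+3}$ solution for a short time, which is
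$C^k$ by Sobolev's inequality. Near the circle the constraints propagate, so
(\ref{EKG}) holds for small $t-t_0>0$ and small $|v|$ of either sign. The flux
through the null surface $v=0$ has the outflow sign, so the new solution agrees
with the old one where $v<0$. This proves (D).

%%% closing

The surface $\Sigma$ is part of a Cauchy surface of the two-ended black hole,
and our results do not depend on the data on the rest of that surface. Given any
$k$, statement (D) therefore provides an open set of admissible smooth data whose
developments are extendible as $C^k$ solutions. Our fall-off conditions fix the
Brown-Henneaux terms of the metric at their BTZ values. This is a normalization,
since nearby values describe a BTZ geometry of nearby mass and spin in other
coordinates \cite{Ban}. Data on a slightly displaced slice, even in $y$, can be
carried to $\Sigma$ by local existence.

For the massless scalar or the Maxwell field, generic mass inflation occurs
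precisely when $0<|J|/M\le5/13$. Above this value the connection is square
integrable at $\cal H$. Above $3/5$ the curvature is bounded, and above $4/5$ the
metric is $C^2$. The value $3/5$ matches the threshold seen numerically in
\cite{PP}, and the power law in (C) is that of the model in \cite{BKS}. For
generic data with $\beta<1$, the Ricci scalar
$-6+3\mu\phi^2+\Pi_m^2-2\Pi_\ell\Pi_n$ is unbounded at every point of $\cal H$
where $p\ne0$. This differs from the model of \cite{CCM}, in which the two fluxes
cross only on a thin ring. The singularity is nevertheless weak, because $h$ has
a finite positive limit.

The mechanism is displayed by (\ref{key}). Each transverse derivative costs a
blueshift $b$, while the spreading of rays away from infinity supplies a damping
$\Delta c$. A similar competition is known from the horizons of wormhole time
machines \cite{MTY}. Here both rates are fixed at infinity, where the back
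reaction vanishes, and this is why their ratio is unchanged by the nonlinear
terms.

We have not treated large data, non-integer $\Delta$ or non-zero net charge. We
have not shown that (A) is sharp when $\beta$ is an integer, and the loss of six
derivatives in (D) is presumably avoidable. Quantum back reaction may still make
the horizon singular \cite{ET}, but for small smooth perturbations of a rapidly
spinning BTZ black hole the classical equations (\ref{EKG}) do not.

\end{document}
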